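\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BL}{{\mathbb{L}}}
\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BU}{{\mathbb{U}}}
\newcommand{\BV}{{\mathbb{V}}}
\newcommand{\Qbar}{{\overline{\mathbb{Q}}}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\HG}{H^1_{\mathrm{Gal}}}

\begin{document}
\title[Potential density for varieties of lines]{Potential density for the variety of lines of every smooth cubic fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

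\begin{abstract}
We prove that rational points are potentially dense on the hyper-K\"ahler variety of lines of every smooth cubic fourfold over a number field. Amerik and Voisin obtained this under an arithmetic genericity hypothesis which forces the Picard rank to be one. We deduce potential density for the Lehn--Lehn--Sorger--van Straten eightfolds and for Hilbert squares of certain $K3$ surfaces. These results give evidence for a conjecture of Campana.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

We fix an embedding $\Qbar \subset \BC$ and a prime $\ell$. Varieties are defined over $\Qbar$ unless we say otherwise.

\subsection{The potential density problem}

Let $X$ be a variety over a number field $k$. Rational points on $X$ are \emph{potentially dense} if $X(k')$ is Zariski dense for some finite extension $k'/k$. This depends only on the birational class of $X_\Qbar$, and it passes to products and to images of dominant rational maps. It holds for unirational varieties and for abelian varieties; see \cite{HT} for the latter.

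Campana's conjecture on special varieties \cite{Ca} predicts potential density whenever $X$ is smooth and projective with trivial canonical bundle. Few simply connected cases are understood. Bogomolov and Tschinkel \cite{BT} treated $K3$ surfaces with an elliptic fibration or an infinite automorphism group, and Hassett and Tschinkel \cite{HT} used abelian fibrations to treat certain Hilbert schemes of points on $K3$ surfaces. All these varieties have Picard rank at least two.

Let $Y \subset \BP^5$ be a smooth cubic fourfold. Its variety of lines $F(Y)$ is a hyper-K\"ahler fourfold, and the varieties $F(Y)$ form a locally complete polarized family with $20$ moduli \cite{BD}. Amerik and Voisin found examples of Picard rank one in this family.

\begin{thm}[Amerik--Voisin \cite{AV}]\label{thm0.1}
Let $Y$ be a cubic fourfold over a number field which satisfies a genericity condition of Terasoma type. Then rational points on $F(Y)$ are potentially dense.
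\end{thm}

A condition of Terasoma type \cite{Te} asks certain Galois representations attached to $Y$ to be as large as those of the generic cubic. The cubics in Theorem \ref{thm0.1} are produced by Hilbert's irreducibility theorem, and their varieties of lines have geometric Picard rank one. Amerik, Bogomolov, and Rovinsky \cite{ABR} later simplified the proof by $p$-adic methods, again for sufficiently general $Y$.

Noether--Lefschetz divisors are Zariski dense, so Theorem \ref{thm0.1} does not cover all the algebraic points of any nonempty open subset of the moduli space. The aim of this paper is to remove the genericity condition altogether.

\subsection{Arbitrary smooth cubic fourfolds}

Our main result is the following.

\begin{thm}\label{thm0.2}
For every smooth cubic fourfold $Y$ over a number field, rational points on $F(Y)$ are potentially dense.
\end{thm}

\begin{rmk}
We know of no earlier locally complete family of polarized hyper-K\"ahler varieties, $K3$ surfaces included, for which potential density holds at every algebraic point of a dense open subset.
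\end{rmk}

The points come from Voisin's rational self-map \cite{V2}
\[
\varphi: F(Y) \dashrightarrow F(Y).
\]
For a general line $L \subset Y$ there is a unique plane tangent to $Y$ along $L$, and this plane cuts out the cycle $2L + \varphi(L)$. Theorem \ref{thm0.2} follows at once from the next statement.

\begin{thm}\label{thm0.4}
Let $Y$ be a smooth cubic fourfold over $\Qbar$. There is a surface $\Sigma \subset F(Y)$ over $\Qbar$ such that
\begin{enumerate}
\item[(i)] $\Sigma$ is birational to an abelian surface,
\item[(ii)] every iterate of $\varphi$ is defined at the generic point of $\Sigma$,
\item[(iii)] the union of the $\varphi^n(\Sigma)$ is Zariski dense in $F(Y)$.
\end{enumerate}
\end{thm}

Two further classes of hyper-K\"ahler varieties are covered as a consequence.

\begin{thm}\label{thm0.5}
Rational points are potentially dense on
\begin{enumerate}
\item[(i)] the eightfold $Z(Y)$ of \cite{LLSvS}, for every smooth cubic fourfold $Y$ over $\Qbar$ which contains no plane;
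\item[(ii)] the Hilbert square $S^{[2]}$, for every $K3$ surface $S$ over $\Qbar$ such that $S^{[2]}_\BC$ is birational to the variety of lines of a smooth complex cubic fourfold.
\end{enumerate}
\end{thm}

Part (ii) applies to a Zariski general $K3$ surface of degree $14$ by \cite{BD}. It also applies to the $K3$ surfaces of degree $2(n^2+n+1)$, $n \geq 2$, which Hassett \cite{Ha} attaches to general special cubics of that discriminant. These Hilbert squares have Picard rank at least two, so they lie outside the scope of Theorem \ref{thm0.1}.

\subsection{Relation to earlier work}

The plan of iterating a surface of lines in a hyperplane section is due to Amerik and Voisin \cite{AV}. So is the use of $\ell$-adic Abel--Jacobi classes and Hilbert irreducibility to control the iterates. As in their work, one has to rule out that the orbit closure is a surface or a divisor.

Our proof differs in that $Y$ is fixed and nothing is assumed about its Hodge structure. Only the surface is chosen generically, so that its Abel--Jacobi class is nondegenerate in the sense of Section \ref{sec2.3}. If the orbit closure is a divisor, we apply the Darboux--Jouanolou theorem to its characteristic foliation. Nondegeneracy then forces the divisor to be totally invariant, which the eigenvalues of $\varphi^*$ on $H^2$ do not allow.

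\section{Lines on cubic fourfolds}

For the rest of the paper $Y$ is a smooth cubic fourfold, $X = F(Y)$, and $\sigma$ is a symplectic form on $X$. For a hyperplane $H \subset \BP^5$ we write $Y_H = Y \cap H$. This section collects the geometry that we need, with care taken that it holds for every smooth $Y$. A general reference is \cite{Hu}.

\subsection{The self-map}

Let $X^\circ \subset X$ be the open set of lines of the first type whose tangent plane is not contained in $Y$. The map $\varphi$ is a morphism on $X^\circ$. Lines of the second type form a set of dimension at most two \cite{CG}, and $Y$ contains only finitely many planes. Hence $X \setminus X^\circ$ has codimension at least two, and $\varphi^*$ is defined on
\[
H^2(X, \BQ) = H^2(X^\circ, \BQ).
\]
Let $X^\circ_r \subset X$ be the open set of points whose first $r$ iterates, starting with the point itself, lie in $X^\circ$.

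\begin{lem}\label{lem1.1}
Let $r \geq 1$.
\begin{enumerate}
\item[(i)] We have $\varphi^*\sigma = -2\sigma$. The morphism $\varphi^r: X^\circ_r \to X$ is \'etale of degree $16^r$, and each of its fibers has at most $16^r$ points.
\item[(ii)] If $\varphi^r$ maps a prime divisor $D$ to itself, then $\deg(\varphi^r|_D) < 16^r$.
\end{enumerate}
\end{lem}

\begin{proof}
For a very general complex cubic, $\varphi^*$ multiplies the Pl\"ucker class by $7$ and the primitive part of $H^2$ by $-2$; see \cite{V2, Am, AV}. The sets $X^\circ$ form an open subset of the universal variety of lines, on which $\varphi$ is a morphism and whose complement has codimension at least two in every fiber. So $\varphi^*$ is locally constant in the family, and the same description holds for every smooth cubic.

In particular $\varphi^*\sigma = -2\sigma$. The form $\varphi^*\sigma^2 = 4\sigma^2$ has no zeros, so $\varphi$ is \'etale on $X^\circ$. Integrating $(\sigma\bar\sigma)^2$ shows that its degree is $16$. This proves (i).

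Since $\varphi$ is \'etale, the complement of $X^\circ_r$ has codimension at least two. Therefore $(\varphi^r)^* = (\varphi^*)^r$ on $H^2(X,\BQ)$, with eigenvalues $7^r$ and $(-2)^r$. The divisor $(\varphi^r)^*D$ is reduced, and each of its components dominates $D$. If $\deg(\varphi^r|_D) \geq 16^r$, then (i) leaves no room for a component other than $D$. The nonzero class $[D]$ would then be an eigenvector with eigenvalue $1$, which is impossible.
\end{proof}

\subsection{Hyperplane sections}

The threefold $Y_H$ has isolated singularities. The lines in its smooth locus have normal bundle $\CO^{\oplus 2}$ or $\CO(1) \oplus \CO(-1)$, so they form a smooth surface. The lines of $Y$ through a given point are cut out in $\BP^3$ by a quadric and a cubic equation, not both zero. They form a set of dimension at most two, whose two-dimensional components are uniruled.

It follows that $F(Y_H) \subset X$, the zero locus of a section of a rank two bundle, has pure dimension two for every $H$. It is Lagrangian when $Y_H$ is smooth \cite{V1}. The integral of the semipositive form $\sigma\bar\sigma$ over $F(Y_H)$ does not depend on $H$, so every component of every $F(Y_H)$ is Lagrangian.

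\begin{lem}\label{lem1.2}
There are a smooth connected variety $B$, a smooth projective morphism $\CW \to B$, and a dominant morphism $e: \CW \to X$ with the following properties. Each fiber $\CW_b$ is birational to an abelian surface, and $e_b: \CW_b \to X$ maps it onto a component of $F(Y_H)$ for some $H$.
\end{lem}

\begin{proof}
A general complex cubic fourfold has a two-dimensional family of hyperplane sections with three nodes whose surfaces of lines are birational to abelian surfaces \cite{V2, AV}. Let $\CT$ be the closure of the set of these pairs in the space of all pairs $(Y', H)$ with $Y'$ smooth. By semicontinuity, the fiber $\CT_Y \subset (\BP^5)^\vee$ has dimension at least two. The hyperplanes containing a given line form a $\BP^3$, which must meet $\CT_Y$.

Thus a very general point of $X(\BC)$ lies on a component $\Sigma$ of $F(Y_H)$ with $H \in \CT_Y(\BC)$. Since $X$ is not uniruled, neither is $\Sigma$. Choose a general curve in $\CT$ through $(Y,H)$. The surfaces of lines over this curve form a zero locus of pure dimension three, so $\Sigma$ is a component of a degeneration of surfaces birational to abelian surfaces.

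After a finite base change, the generic fiber is birational to an abelian surface with a regular semistable model, whose special fiber is an abelian surface or a union of ruled surfaces \cite{Ku}. Consider a divisor above $\Sigma$ in the normalization of our family. By Abhyankar's theorem \cite[VI.1.2]{Ko}, it is ruled or birational to a component of that special fiber. Hence $\Sigma$ is dominated by an abelian surface.

We have shown that a very general point of $X(\BC)$ lies on a component of some $F(Y_H)$ which is dominated by an abelian surface. Such data belong to countably many families defined over $\Qbar$, and one of these families dominates $X$. We resolve the resulting rational map and shrink the base.
\end{proof}

\begin{lem}\label{lem1.3}
Let $\Sigma$ be a component of $F(Y_H)$ which meets $X^\circ$ and is not uniruled. Then $\varphi|_\Sigma$ has degree at most $6$ onto its image.
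\end{lem}

\begin{proof}
We may assume that $\varphi|_\Sigma$ is not the identity. As $\Sigma$ is not uniruled, its lines do not all pass through one point. So a general $L \in \Sigma$ lies in the smooth locus of $Y_H$.

We claim that $\varphi(L) \not\subset H$. Otherwise $H$ contains the tangent plane along $L$, and $N_{L/Y_H} = \CO(1) \oplus \CO(-1)$. The lines of $\Sigma$ then sweep out only a surface. A surface with a two-dimensional family of lines is a plane, so $\Sigma$ would be rational. This proves the claim.

A general line $L'$ in the image of $\Sigma$ therefore meets $H$ in a single point $p$. Its preimages in $\Sigma$ are general points of $\Sigma$. They meet $L'$ and lie in $H$, so they pass through $p$, and $p$ is a smooth point of $Y_H$. The lines of $Y_H$ through $p$ are cut out in $\BP^2$ by the second fundamental form and a nonzero cubic equation. This set has at most $6$ isolated points, so it suffices to show that the preimages of $L'$ are isolated in it.

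Suppose they are not. Then $\Sigma$ is covered by curves of lines through such points $p$. The general one of these curves is not rational. So it is a smooth plane cubic, the second fundamental form vanishes at $p$, and the tangent hyperplane section of $Y_H$ at $p$ is a cone with $p$ as its only vertex. The points $p$ move in a curve, along which the Gauss map has zero differential and is therefore constant. This gives one cone with infinitely many vertices, a contradiction.
\end{proof}

\section{Abel--Jacobi classes}

Let $T \subset H^2(X, \BQ)$ be the transcendental part. It is the smallest rational subspace whose complexification contains $\sigma$. In particular, a $\BQ$-linear map on $T$ which kills $\sigma$ is zero. The goal of this section is Proposition \ref{prop2.3}, which selects the surface of Theorem \ref{thm0.4}.

\subsection{Definition and functoriality}

By a \emph{Galois module} we mean a continuous finite-dimensional $\BQ_\ell$-representation of some open subgroup of $\mathrm{Gal}(\Qbar/\BQ)$. We allow the subgroup to shrink at any time. Rational cohomology groups become Galois modules after tensoring with $\BQ_\ell$, and we omit this from the notation. For example, $T$ is a Galois module, being the orthogonal complement of the divisor classes. For a Galois module $M$ we set
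\[
\HG(M) := \varinjlim_k H^1(\mathrm{Gal}(\Qbar/k), M),
\]
where $k$ runs over sufficiently large number fields. A class in $\HG(M)$ \emph{vanishes modulo} a submodule $U$ if its image in $\HG(M/U)$ is zero.

Let $W$ be a smooth connected projective variety, and let $g: W \to X$ be a morphism with $g^*\sigma = 0$. Then $g^*T = 0$. Since $H^1(X) = 0$, the relative cohomology group $H^2(X,W)$, defined by the mapping cone of $g$, contains an extension of Galois modules
\begin{equation}\label{ext}
0 \to H^1(W) \to M(g) \to T \to 0.
\end{equation}
We denote its class by
\[
a(g) \in \HG\big(\Hom(T, H^1(W))\big).
\]
For a morphism $h: W' \to W$ we have $a(g \circ h) = h^*a(g)$. As $H^1$ is a birational invariant, $M(g)$ and $a(g)$ make sense for rational maps too.

We will use the following consequence of Poincar\'e reducibility without comment: a sub-Hodge structure of $H^1(W,\BQ)$ is a direct summand as a Galois module. Its inclusion therefore induces an injection on $\HG(\Hom(T,-))$.

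\begin{lem}\label{lem2.1}
If $g(W)$ meets $X^\circ$, then $a(\varphi \circ g) = -2\,a(g)$.
\end{lem}

\begin{proof}
Let $\pi: \widetilde{X} \to X$ be a resolution of $\varphi$ which is an isomorphism over $X^\circ$, and let $\widetilde\varphi = \varphi \circ \pi$. After blowing up $W$, we can lift $g$ to $\widetilde{X}$. Since $H^1(\widetilde X) = 0$, there is an extension
\[
0 \to H^1(W) \to H^2(\widetilde X, W) \to \ker\big(H^2(\widetilde X) \to H^2(W)\big) \to 0.
\]
Its pullbacks along $\pi^*|_T$ and $\widetilde\varphi^*|_T$ are $M(g)$ and $M(\varphi \circ g)$. The map $\widetilde\varphi^* + 2\pi^*$ kills $\sigma$, hence all of $T$.
\end{proof}

\subsection{Families}

Let $f: \CW \to S$ be a smooth projective morphism with connected fibers over a smooth connected variety. Let $g: \CW \to X$ be a morphism such that $g^*\sigma$ vanishes on the fibers. We set $\BV = R^1f_*\BQ$. The classes in $g^*T$ vanish on the fibers, so the Leray spectral sequence gives a class
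\[
c \in \Hom\big(T, H^1(S(\BC), \BV)\big) = H^1\big(S(\BC), \Hom(T, \BV)\big).
\]
The extensions $M(g_s)$ are the fibers of an extension of lisse sheaves
\[
0 \to \BV \to \CM \to T \to 0
\]
on a model of $S$ over a number field. It is obtained from the cone of $R\Gamma(X, \BQ_\ell) \to Rf_*\BQ_\ell$, and its class on $S(\BC)$ is $c$, up to sign.

Contracting $g^*\sigma$ with lifts of tangent vectors of $S$ gives linear maps
\[
\theta_s: T_sS \to H^{1,0}(\CW_s).
\]
They form a closed $\BV_\BC$-valued one-form $\theta$, which represents $c(\sigma)$.

\begin{lem}\label{lem2.2}
In this situation the following hold.
\begin{enumerate}
\item[(i)] Let $\BU \subset \Hom(T,\BV)$ be a lisse subsheaf defined over a number field, and assume that $c$ has zero image in $H^1(S(\BC), \Hom(T,\BV)/\BU)$. Then there is one class in
\[
\HG\big(H^0(S, \Hom(T,\BV)/\BU)\big)
\]
whose restriction to each $s \in S(\Qbar)$ is $a(g_s)$ modulo $\BU_s$.
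\item[(ii)] Let $\BL \subset \BV_\BC$ be a complex local subsystem, and assume that $c(\sigma)$ has zero image in $H^1(S(\BC), \BV_\BC/\BL)$. If $\BL_s$ is the sum of its intersections with $H^{1,0}$ and $H^{0,1}$, then $\theta_s$ takes values in $\BL_s$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is the inflation--restriction sequence for the geometric fundamental group inside the arithmetic one.

For (ii) we use two theorems of Deligne \cite{De}. By semisimplicity there is a flat projector of $\BV_\BC$ onto $\BL$. By the theorem of the fixed part, its component $P$ of type $(0,0)$ is again flat. At $s$, this component is an average under the Hodge circle action, which preserves $\BL_s$. So $P$ is still a projector onto $\BL$, and $(1-P)c(\sigma) = 0$.

Let $C \subset S_\BC$ be a smooth affine curve through $s$, with smooth completion $\overline{C}$. The form $g^*\sigma$ extends holomorphically to any smooth completion of $f^{-1}(C)$. Hence $\theta|_C$, and with it $(1-P)\theta|_C$, lies in
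\[
H^0\big(\overline{C},\, \Omega^1_{\overline{C}}(\log (\overline{C} \setminus C)) \otimes F^1\overline{\BV}\big),
\]
where $\overline{\BV}$ is the canonical extension. By \cite{Zu}, this space is $F^2H^1(C, \BV_\BC)$; in particular it injects into cohomology. Therefore $(1-P)\theta|_C = 0$. The tangent direction of $C$ at $s$ was arbitrary.
\end{proof}

\subsection{Nondegenerate surfaces}\label{sec2.3}

Let $g: W \dashrightarrow X$ be a rational map with $g^*\sigma = 0$. We call $g$ \emph{nondegenerate} if it has the following property:

\medskip
\noindent $(\ast)$ Let $U \subset \Hom(T, H^1(W,\BQ))$ be a sub-Hodge structure which is also a Galois submodule. If $a(g)$ vanishes modulo $U$, then
\[
H^{1,0}(W) \subset U_\BC(\sigma) := \{ u(\sigma) \mid u \in U_\BC\}.
\]
Taking $U = \Hom(T,N)$, we obtain the following special case:

\medskip
\noindent $(\ast\ast)$ If $N \subsetneq H^1(W,\BQ)$ is a sub-Hodge structure, then $a(g)$ does not vanish modulo $\Hom(T,N)$.
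\medskip

Let $Z_1, \dots, Z_t$ be resolutions of the Lagrangian surfaces among the components of $X \setminus X^\circ$, and let $j_i: Z_i \to X$ be the natural maps.

\begin{prop}\label{prop2.3}
In the family of Lemma \ref{lem1.2}, there is a point $b \in B(\Qbar)$ such that
\begin{enumerate}
\item[(i)] $e_b$ is nondegenerate,
\item[(ii)] the Galois module $M(e_b)$ is not isomorphic to any $M(j_i)$.
\end{enumerate}
\end{prop}

\begin{proof}
We first choose $b$, and then check the two properties.
\medskip

{\bf \noindent Step 1.} At a general point of $\CW$ the differential of $e$ is surjective, and it identifies the tangent plane of the fiber with a Lagrangian plane. So $\theta_b$ is surjective for general $b$. We shrink $B$ so that this holds for every $b$.

Fix a number field $k$ over which all the data are defined. Let $G$ be the image of $\pi_1(B_k)$ acting on
\[
\CM \oplus M(j_1) \oplus \cdots \oplus M(j_t),
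\]
where the $M(j_i)$ are pulled back from $\mathrm{Spec}(k)$. This is a compact $\ell$-adic Lie group. By Serre's form of Hilbert's irreducibility theorem \cite[Section 10.6]{Se}, there is a point $b \in B(\Qbar)$ such that the image of $\mathrm{Gal}(\Qbar/k(b))$ is open in $G$. We fix such a point. Every open subgroup of this Galois group then has open image $G' \subset G$. The preimage of $G'$ in $\pi_1(B(\BC), b)$ has finite index, so it defines a finite \'etale cover $B' \to B$.
\medskip

{\bf \noindent Step 2.} Let $U$ be as in $(\ast)$, and assume that $a(e_b)$ vanishes modulo $U$. A linear splitting of (\ref{ext}) defines a cocycle on $G$. For $G'$ small enough, $U$ is stable under $G'$ and the cocycle is a coboundary on $G'$ modulo $U$. Thus $U$ extends to a local subsystem $\BU$ on $B'$, and $c$ has zero image in $H^1(B'(\BC), \Hom(T,\BV)/\BU)$.

Evaluation at $\sigma$ gives a local subsystem $\BL = \BU_\BC(\sigma)$ of $\BV_\BC$ which satisfies the hypotheses of Lemma \ref{lem2.2}(ii) at $b$. Hence
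\[
H^{1,0}(\CW_b) = \mathrm{im}(\theta_b) \subset U_\BC(\sigma).
\]
This proves (i).
\medskip

{\bf \noindent Step 3.} An isomorphism $M(e_b) \simeq M(j_i)$ would commute with some $G'$. The geometric fundamental group acts trivially on $M(j_i)$. So $\CM$ would be constant on $B'(\BC)$, and $c$ would vanish there. Lemma \ref{lem2.2}(ii) with $\BL = 0$ would then give $\theta_b = 0$, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm0.2}, \ref{thm0.4}, and \ref{thm0.5}}

We fix $b$ as in Proposition \ref{prop2.3}. Let $A$ be the abelian surface birational to $\CW_b$, and let $g_0: A \dashrightarrow X$ be the map given by $e_b$.

\subsection{The iterates}

\begin{lem}\label{lem3.1}
For every $n \geq 0$, the map $g_n = \varphi^n \circ g_0$ is defined. The closure $\Sigma_n$ of its image is a Lagrangian surface which meets $X^\circ$. It is birational to an abelian surface $A_n$, and the resulting map $\iota_n: A_n \dashrightarrow X$ is nondegenerate.
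\end{lem}

\begin{proof}
We argue by induction, so we may assume that $\Sigma_0, \dots, \Sigma_{n-1}$ meet $X^\circ$. Then $g_n$ is defined, $g_n^*\sigma = 0$, and Lemma \ref{lem2.1} gives
\begin{equation}\label{scale}
a(g_n) = (-2)^n a(g_0).
\end{equation}
Hence $g_n$ is nondegenerate.

Let $W$ be a resolution of $\Sigma_n$. The class $a(g_n)$ is pulled back from $W$, so $H^1(W) \to H^1(A)$ is surjective by $(\ast\ast)$. Up to translation, $A \to \mathrm{Alb}(W)$ is thus an isogeny onto an abelian surface $A'$, and
\[
\Qbar(A') \subset \Qbar(W) \subset \Qbar(A).
\]
By Galois theory, $W$ is birational to a quotient $A_n$ of $A$ by a finite group of translations. The isogeny $A \to A_n$ identifies $a(\iota_n)$ with $a(g_n)$, so $\iota_n$ is nondegenerate.

Finally, (\ref{scale}) shows that $M(\iota_n) \simeq M(e_b)$ as Galois modules. By Proposition \ref{prop2.3}(ii), the surface $\Sigma_n$ is not a component of $X \setminus X^\circ$.
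\end{proof}

\begin{lem}\label{lem3.2}
The surfaces $\Sigma_n$ are pairwise distinct.
\end{lem}

\begin{proof}
If not, there is an integer $r \geq 1$ with $\Sigma_{2r} = \Sigma_r$. Then $\varphi^r$ induces a surjective morphism $u: A_r \to A_r$, and
\[
u^*a(\iota_r) = (-2)^r a(\iota_r)
\]
by Lemma \ref{lem2.1}. So $a(\iota_r)$ vanishes modulo $\Hom(T,N)$, where $N$ is the kernel of $u^* - (-2)^r$ on $H^1(A_r,\BQ)$. By $(\ast\ast)$ we get $u^* = (-2)^r$, and $\deg(u) = 16^r$.

A general point of $\Sigma_r$ thus has $16^r$ preimages under $\varphi^r$ in $\Sigma_r \cap X^\circ_r$. It also has a preimage in $\Sigma_0 \cap X^\circ_r$. By Lemma \ref{lem1.1}(i), this forces $\Sigma_0 = \Sigma_r$. But Lemmas \ref{lem1.3} and \ref{lem1.1}(i) give
\[
\deg(\varphi^r|_{\Sigma_0}) \leq 6 \cdot 16^{r-1} < 16^r. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm0.4}}

We take $\Sigma = \Sigma_0$. Properties (i) and (ii) are contained in Lemma \ref{lem3.1}. Suppose that (iii) fails.

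By Lemma \ref{lem3.2}, the closure of $\bigcup_n \Sigma_n$ has dimension three. Its three-dimensional components form a finite set which $\varphi$ maps to itself. So there are a prime divisor $D$ containing infinitely many $\Sigma_n$, and an integer $r \geq 1$, such that $\varphi^r$ restricts to a dominant map
\[
\psi: D \dashrightarrow D.
\]
Set $\mu = (-2)^r$. We will prove that
\begin{equation}\label{goal}
\deg(\psi) \geq \mu^4 = 16^r,
\end{equation}
which contradicts Lemma \ref{lem1.1}(ii).

The form $\omega = \sigma|_D$ has rank two on the smooth locus of $D$, and $\psi^*\omega = \mu\omega$. Its kernel is the \emph{characteristic foliation} of $D$. A Lagrangian surface in $D$ which meets the smooth locus is invariant under this foliation.

We use the Darboux--Jouanolou theorem \cite{Jo}, in the form proved in \cite{BLLM}: \emph{a vector field on an irreducible complex affine variety which has infinitely many invariant prime divisors has a nonconstant rational first integral.} Let $Q$ be a smooth projective model of the field of rational first integrals of the characteristic foliation. Choose a resolution $\widetilde{D}$ of $D$ with a morphism
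\[
q: \widetilde{D} \to Q.
\]
Its general fiber is connected. Applying the theorem to the geometric generic fiber of $q$, we see that only finitely many invariant prime divisors dominate $Q$. Hence $Q$ has dimension $1$ or $2$, and all but finitely many of the $\Sigma_n \subset D$ fail to dominate $Q$.

The map $\psi$ preserves the foliation, so it descends to a dominant map $\psi_Q: Q \dashrightarrow Q$. Let $Q^\circ \subset Q$ be a dense open set over which $q$ is smooth. The fibers $W_s$, $s \in Q^\circ$, are tangent to the kernel of $\omega$ and have dimension at most two, so $\omega$ vanishes on them. The notation $\BV$, $c$, $\theta$ of Section 2.2 therefore applies to the maps $h_s: W_s \to X$. For general $s$ we have dominant maps $\psi_s: W_s \dashrightarrow W_{\psi_Q(s)}$, and Lemma \ref{lem2.1} gives
\begin{equation}\label{equivariance}
\psi_s^*\, a(h_{\psi_Q(s)}) = \mu\, a(h_s).
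\end{equation}

We treat the two possible dimensions separately:
\begin{enumerate}
\item[(A)] $\dim(Q) = 2$;
\item[(B)] $\dim(Q) = 1$.
\end{enumerate}

\begin{proof}[Proof of (\ref{goal}) in case (A)]
Here the $W_s$ are curves. The form $\omega$ is closed and its kernel is vertical, so $\omega = q^*\omega_Q$ for a nonzero two-form $\omega_Q$ on $Q^\circ$. Pulling back to a general ample surface in $\widetilde D$ shows that $\int \omega_Q \wedge \overline{\omega}_Q$ is finite. From $\psi_Q^*\omega_Q = \mu\omega_Q$ we obtain
\begin{equation}\label{degQ}
\deg(\psi_Q) = \mu^2.
\end{equation}

Since $\omega$ comes from the base, we have $c(\sigma) = 0$, and hence $c = 0$. Let $I = H^0(Q^\circ, \BV)$ be the fixed part. It is a sub-Hodge structure of every $H^1(W_s, \BQ)$. By Lemma \ref{lem2.2}(i), all the classes $a(h_s)$ come from a single class
\[
a \in \HG(\Hom(T,I)).
\]

We claim that $a \neq 0$. Choose $\Sigma_n \subset D$ whose strict transform meets $q^{-1}(Q^\circ)$ and does not dominate $Q$. It is covered by fibers $W_s$, and a general one of them has a nonconstant map to $A_n$. The kernel $N$ of $H^1(A_n,\BQ) \to H^1(W_s,\BQ)$ is a proper sub-Hodge structure. If $a(h_s) = 0$, then $a(\iota_n)$ vanishes modulo $\Hom(T,N)$, contrary to $(\ast\ast)$. This proves the claim.

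The maps $\psi_s^*$ define an endomorphism $u$ of the Hodge structure $I$, and (\ref{equivariance}) gives $ua = \mu a$. As $a \neq 0$, the integer $\mu$ is an eigenvalue of $u$. On the other hand, $u$ multiplies the polarization given by cup product by $\deg(\psi_s)$. So all its eigenvalues have absolute value $\deg(\psi_s)^{1/2}$. We conclude that $\deg(\psi_s) = \mu^2$, and together with (\ref{degQ}) this gives (\ref{goal}).
\end{proof}

\begin{proof}[Proof of (\ref{goal}) in case (B)]
Now all but finitely many $\Sigma_n \subset D$ are images of smooth fibers of $q$. By the deformation invariance of the plurigenera and the irregularity, every $W_s$ is birational to an abelian surface. The maps $\psi_s$ give an isomorphism
\begin{equation}\label{isoV}
\psi_Q^*\BV \simeq \BV
\end{equation}
of rational variations of Hodge structure on a dense open set. By Lemma \ref{lem3.2}, the map $\psi_Q$ has an infinite orbit. We continue in three steps.
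\medskip

{\bf \noindent Step 1: the family is isotrivial.} Suppose that $\deg(\psi_Q) > 1$. The degree of the Hodge bundle of $\BV$, computed after semistable reduction, is invariant under isogeny and is multiplied by $\deg(\psi_Q)$ under pullback. By (\ref{isoV}) it is zero, so the period map is constant.

Suppose instead that $\psi_Q$ is an automorphism. It has infinite order, and it preserves the finite set $R \subset Q$ of points with nontrivial local monodromy. So either $Q = \BP^1$ and $|R| \leq 2$, or $Q$ has genus one and $R$ is empty. The universal cover of $Q \setminus R$ is $\BP^1$ or $\BC$, and the period map is constant by Liouville's theorem.

In both cases $\BV$ has finite monodromy. Let $Q' \to Q$ be the ramified cover defined by the kernel of the monodromy. By (\ref{isoV}), the map $\psi_Q$ lifts to a self-map $\psi'$ of $Q'$. It has an infinite orbit, so $Q'$ has genus at most one. We pull the family back to the preimage $S \subset Q'$ of $Q^\circ$. There $\BV$ is a constant Hodge structure $V$ of rank four, which we identify with $H^1(A_n, \BQ)$ for one of the fibers $\Sigma_n$. The maps $\psi_s^*$ define a single automorphism $u$ of $V$, compatible with the Hodge structure and the Galois action, and
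\begin{equation}\label{degfiber}
\deg(\psi_s) = \det(u).
\end{equation}

{\bf \noindent Step 2: the Leray class.} The class $c$ is a morphism of mixed Hodge structures $T \to H^1(S) \otimes V$; see \cite{Zu}. For weight reasons it lands in $H^1(Q') \otimes V$. Since $\omega \neq 0$, we have $\theta \neq 0$, and so $c(\sigma) \neq 0$ by Lemma \ref{lem2.2}(ii). Therefore $Q'$ has genus one, and
\[
c(\sigma) = w \otimes \eta, \qquad 0 \neq w \in H^{1,0}(Q'), \quad 0 \neq \eta \in V^{1,0}.
\]
By Lemma \ref{lem2.2}(ii) again, $\theta$ takes values in $\BC\eta$. So the characteristic foliation on a general fiber is the kernel of $\eta$. If $\eta$ lay in the complexification of a sub-Hodge structure of rank two, the leaves would be the fibers of a fibration by curves. Then $D$ would have two independent first integrals, contrary to (B). Thus
\begin{equation}\label{irrational}
\eta \notin N_\BC \quad \text{for every sub-Hodge structure } N \subsetneq V.
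\end{equation}

We now view $c$ as a map $H_1(Q', \BQ) \to \Hom(T,V)$, and let $U$ be its image. This is a sub-Hodge structure and a Galois submodule, and
\[
U_\BC(\sigma) = \BC\eta.
\]
The identity $\psi^*\omega = \mu\omega$ gives $u \circ c(\psi'_*\gamma) = \mu\, c(\gamma)$ for all $\gamma \in H_1(Q',\BQ)$. Hence $u$ preserves $U$, and $\eta$ is an eigenvector of $u$.
\medskip

{\bf \noindent Step 3: the degree.} By construction, $c$ vanishes modulo $U$. Lemma \ref{lem2.2}(i) shows that the image
\[
\bar{a} \in \HG\big(\Hom(T,V)/U\big)
\]
of $a(h_s)$ does not depend on $s \in S(\Qbar)$. By (\ref{equivariance}), it satisfies $u\bar a = \mu \bar a$.

Write $V = N \oplus N'$, where $u - \mu$ is nilpotent on $N$ and invertible on $N'$. Both summands are sub-Hodge structures and Galois submodules. The operator $u - \mu$ is invertible on the quotient of $\Hom(T,V)$ by $U + \Hom(T,N)$. So $a(\iota_n)$ vanishes modulo $U + \Hom(T,N)$, and $(\ast)$ gives
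\[
V^{1,0} \subset \BC\eta + N_\BC.
\]
As $V^{1,0}$ has dimension two, $N \neq 0$. The eigenvector $\eta$ lies in $N_\BC$ or in $N'_\BC$, so (\ref{irrational}) forces $N = V$. Hence $\det(u) = \mu^4$, and (\ref{goal}) follows from (\ref{degfiber}).
\end{proof}

Both cases contradict Lemma \ref{lem1.1}(ii), and Theorem \ref{thm0.4} is proved. \qed

\subsection{Proof of Theorem \ref{thm0.2}}

Choose a number field $k$ over which $Y$, $A$, and $g_0$ are defined. After enlarging $k$, the set $A(k)$ is Zariski dense in $A$. The map $\varphi$ is defined over $k$, and so is every $g_n$. Hence the Zariski closure of $X(k)$ contains every $\Sigma_n$. By Theorem \ref{thm0.4}, it is all of $X$. \qed

\subsection{Proof of Theorem \ref{thm0.5}}

Voisin \cite[Proposition 4.8]{V3} constructed a dominant rational map
\[
F(Y) \times F(Y) \dashrightarrow Z(Y).
\]
Spreading out and specializing gives such a map over $\Qbar$, so (i) follows from Theorem \ref{thm0.2}.

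For (ii), spread the complex cubic and the birational map out over a finitely generated $\Qbar$-algebra, keeping $S$ fixed. A general closed point gives a smooth cubic fourfold $Y$ over $\Qbar$ with $F(Y)$ birational to $S^{[2]}$, and Theorem \ref{thm0.2} applies again. \qed

\end{document}
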